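# Generic smoothness fails for Z/2 harmonic 1-forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every closed oriented manifold of dimension at least three has a nonempty open set of metrics, each of which carries a Z/2 harmonic 1-form whose branch set is not a submanifold. We also give an explicit homology 3-sphere on which Taubes' boundary of the moduli space of flat $\mathrm{SL}_2(\mathbb C)$ connections is nonempty and, for a generic metric, contains no form with smooth branch set. This answers a question of J. Chen in the negative. The obstruction is hyperbolic volume.

## 1. Introduction

Let $(M,g)$ be a closed connected oriented Riemannian manifold of dimension $n\ge3$. Metrics are smooth, and the space of metrics has the $C^\infty$ topology.

A *Z/2 harmonic 1-form* consists of a closed set $Z\subsetneq M$, a flat line bundle $\mathcal I\to M\setminus Z$ with structure group $\pm1$, and a nowhere zero $\mathcal I$-valued 1-form $v$ such that
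$$dv=d^*v=0,\qquad \nabla v\in L^2,\qquad |v|\le C\operatorname{dist}(\cdot,Z)^\delta\ \text{ for some }\delta>0.$$
The set $Z$ is the *zero locus*. The *branch set* $\Sigma\subset Z$ consists of the points with no neighborhood $U$ such that $\mathcal I$ is trivial on $U\setminus Z$. Points of $Z\setminus\Sigma$ are *ordinary zeros*; near one, $v=\pm df$ for a smooth harmonic function $f$.

Taubes [T1] compactified the moduli space of flat $\mathrm{SL}_2(\mathbb C)$ connections on a 3-manifold by such forms. We call the set of added points the *Taubes boundary*.

The deformation theory of these objects [D, P] assumes that $\Sigma$ is a smooth submanifold. A folklore conjecture, usually attributed to Taubes, says that this holds for generic metrics. Chen [C, Question 1.3] asks how general the smooth nondegenerate forms are, and whether the Taubes boundary always contains one.

**Previous results.**

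- In dimension three, $Z$ is rectifiable and has finite length (Taubes [T2], Zhang [Z]). See [LPZ] for recent work at points of lowest frequency.
- Forms with smooth nondegenerate branch set persist under perturbation of the metric (Donaldson [D]). Their ordinary zeros are generically isolated (Chen [C]). They exist on every closed oriented 3-manifold for some metric (Chen–He [CH]).
- Non-smooth branch sets are known for specially chosen metrics. Examples are the cones of Taubes–Wu [TW], and the graphs and Cantor sets of Chen–He [CH]. Vertices can be resolved by a surgery that changes the metric [CHY, CH].
- He–Wentworth–Zhang [HWZ] identified the points of the Taubes boundary as differentials of harmonic maps to trees. They also constructed forms for every metric on Haken and reducible 3-manifolds.

These results leave open whether non-smooth branch sets disappear for generic metrics. We prove that they do not. A *triod* is a space homeomorphic to the letter Y. A set containing a triod is not contained in any topological 1-manifold.

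**Theorem A.** *Every closed connected oriented manifold of dimension $n\ge3$ has a nonempty open set of metrics, each of which carries a Z/2 harmonic 1-form with non-smooth branch set. More precisely, the points of $\Sigma$ near which $\Sigma$ is not a smooth submanifold form a set of positive $\mathcal H^{n-3}$ measure. If $n=3$, then $\Sigma$ contains a triod.*

The next theorem concerns actual limits of flat connections. Let $Y$ be the integral homology sphere obtained by $+1$ surgery on the connected sum of the right-handed trefoil and the figure-eight knot.

**Theorem B.** *For every metric on $Y$, the Taubes boundary is finite and nonempty, and the zero locus of each of its points contains a triod. For a residual set of metrics, the branch set of each of its points contains a triod.*

**Theorem C.** *Suppose that a closed oriented 3-manifold $M$ has a map of nonzero degree to a closed irreducible oriented 3-manifold with a cusped hyperbolic JSJ piece. Then every metric on $M$ carries a Z/2 harmonic 1-form whose zero locus contains a triod. For a residual set of metrics, the triod lies in the branch set.*

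By [HS], every closed hyperbolic 3-manifold has a finite cover to which Theorem C applies.

These theorems are consistent with the weaker expectation of Haydys–Mazzeo–Takahashi [HMT] that $\Sigma$ is generically a graph. They show that vertices cannot be avoided. We make no claim about spinors twisted by a generic connection.

**Method.** For Theorem A we prove a persistence theorem that does not require $\Sigma$ to be smooth (§3). We then place a tetrahedral vertex on any manifold (§4) and show by a degree argument that a singularity survives perturbation (§5). For Theorems B and C we show that a volume invariant vanishes unless $Z$ contains a triod (§6), and that ordinary zeros are generically isolated however irregular $\Sigma$ is (§7). The proofs are completed in §8.

## 2. Preliminaries

### Harmonic maps to trees

A *tree* is either a simplicial tree with unit edges or a *star* $S_k$, the union of $k$ half-lines (*legs*) glued at a point $p$. A map to a tree is *harmonic* if it locally minimizes the energy $E$. We use the following results of Gromov–Schoen [GS], Korevaar–Schoen [KS1, KS2] and X. Sun [XS].

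**(H1)** The Dirichlet problem with Lipschitz data on a compact smooth domain has a unique solution. If $\pi_1M$ acts on a tree $T$ fixing no point and no end, there is a nonconstant equivariant minimizer $\widetilde M\to T$. In both settings, a minimizer $u$ and any competitor $u'$ satisfy
$$\int|\nabla d(u,u')|^2\le E(u')-E(u).\tag{1}$$
The distance between two harmonic maps is subharmonic, as is a convex function of a harmonic map.

**(H2)** Harmonic maps are locally Lipschitz, with bounds in terms of the energy or the oscillation. Let $u$ be nonconstant on a connected domain. Then
$$e^{Cr}\,r\int_{B_r(x)}|\nabla u|^2\Big/\int_{\partial B_r(x)}d(u,u(x))^2$$
is nondecreasing for small $r$. Its limit at $r=0$ is the *order* $\operatorname{ord}_u(x)\ge1$.

- If the order is $1$, then $u=\gamma\circ f$ near $x$, where $\gamma$ is a unit speed geodesic and $f$ is harmonic with $df\ne0$.
- The remaining points form a closed set $Z(u)$ of Hausdorff dimension at most $n-2$. Locally $|\nabla u|\le C\operatorname{dist}(\cdot,Z(u))^\delta$ for some $\delta>0$.

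**(H3)** Let the target be a star, and write $|u|=d(u,p)$. A bounded sequence of harmonic maps, for smoothly converging metrics, subconverges locally uniformly to a harmonic map, and the local energies converge. So the order is upper semicontinuous in $(x,u,g)$. Moreover $\Delta|u|^2=2|\nabla u|^2$, and the monotonicity in (H2) also holds with $p$ in place of $u(x)$. Consequently $\operatorname{ord}_u(x)$ is the vanishing order of $d(u,u(x))$, and
$$\sup_{B_{2r}(x)}|u|\le D\sup_{B_r(x)}|u|$$
for small $r$. This doubling estimate is uniform for $x$ in a compact set, along any sequence converging to a nonconstant map.

The local forms $\pm df$ in (H2) define a two-valued harmonic 1-form $du$ with zero locus $Z(u)$. On a closed manifold the condition $\nabla v\in L^2$ follows from the other conditions in the definition. Indeed, let $\chi\ge0$ be nondecreasing and zero near $0$. The Bochner formula gives
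$$\int\chi(|v|^2)\big(|\nabla v|^2+\mathrm{Ric}(v,v)\big)=-\tfrac12\int\chi'(|v|^2)\,\big|\nabla|v|^2\big|^2\le0,$$
and we let $\chi$ increase to $1$. So the differential of a nonconstant equivariant harmonic map is a Z/2 harmonic 1-form, as in [HWZ]. By (H2), the preimage of the vertices of the tree has measure zero.

We need a "clean-up" lemma. For related statements near particular models see [GS, §5] and [OV].

**Lemma 2.1.** *Let $u_j:(\Omega,g_j)\to S_k$ be harmonic, with $\Omega$ connected. Suppose that $g_j\to g$ smoothly and $u_j\to u$ locally uniformly, with $u$ nonconstant. If $u$ misses an open leg $\ell$ and $K\subset\Omega$ is compact, then $u_j(K)$ misses $\ell$ for large $j$.*

*Proof.* Let $w_j$ equal $|u_j|$ where $u_j\in\ell$, and $0$ elsewhere. It is subharmonic by (H1). Suppose that $w_j(x_j)>0$ with $x_j\in K$, along a subsequence. Put
$$H_j(r)=\sup_{B_r(x_j)}|u_j|,\qquad q_j(r)=H_j(r)^{-1}\sup_{B_r(x_j)}w_j.$$
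Fix $r_0$ so that doubling holds for $r\le2r_0$. The function $q_j$ is continuous, equals $1$ for small $r$, and tends to $0$ uniformly on $[r_0,2r_0]$. Choose $\varepsilon_j\to0$ with $\max_{[r_0,2r_0]}q_j<\varepsilon_j<1$. Let $r_j<r_0$ be the largest radius with $q_j(r_j)=\varepsilon_j$. Then $q_j(2r_j)\le\varepsilon_j$.

Rescale the domain by $r_j^{-1}$ and the target by $H_j(r_j)^{-1}$. By doubling, the rescaled maps are bounded on $B_4$. They subconverge uniformly on $\overline B_2$ to a harmonic map that is not identically $p$, and so takes the value $p$ only on a null set.

On $B_2$, the rescaled $w_j$ is at most $D\varepsilon_j$ and is supported in $\{|u_j|\le D\varepsilon_j\}$, whose measure tends to zero. Hence $w_j/\varepsilon_j\to0$ in $L^1(B_2)$. But $w_j/\varepsilon_j$ is subharmonic and has supremum $1$ on $B_1$. This contradicts the mean value inequality. ∎

### Continua of finite length

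**Lemma 2.2.** *Let $n=3$, and let $S$ be a closed subset of the zero locus of a Z/2 harmonic 1-form. Only countably many components of $S$ have more than one point. Each component is a point, an arc or a circle, or else contains a triod.*

*Proof.* We have $\mathcal H^1(S)<\infty$ by [Z]; see also [HWZ, §3.1]. This gives the first claim. A continuum of finite length is a continuous image of $[0,1]$, and so is locally connected. A locally connected continuum with no triod is a point, an arc or a circle [N, Ch. VIII]. ∎

## 3. A persistence theorem

Call a Z/2 harmonic 1-form $v_0$ on $(M,g_0)$ *of star type* if there are compact smooth domains $N^\pm$, with $\Sigma\subset\operatorname{int}N^-$ and $N^-\subset\operatorname{int}N^+$, such that:

1. $v_0$ has no zeros on $L=N^+\setminus\operatorname{int}N^-$.
2. $R=M\setminus\operatorname{int}N^-$ is connected, and $\mathcal I$ (extended over the ordinary zeros) is nontrivial on $R$.
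3. Each component of $N^+$ has a neighborhood with a finite regular cover on which $v_0=du_0$. Here $u_0$ is a harmonic map to a star, equivariant for an action of the deck group that permutes the legs.

Below, a "map on $N^+$" means an equivariant map on these covers.

**Theorem 3.1.** *Let $v_0$ be of star type. For every $g$ near $g_0$ there is a Z/2 harmonic 1-form $v_g$ on $(M,g)$ that equals $du_g$ on $\operatorname{int}N^+$. The maps $u_g$ are $g$-harmonic, and $u_g\to u_0$ locally uniformly as $g\to g_0$.*

*Proof.* We use Schwarz's alternating method.

*Adding a section to $u_0$.* Near each point of $L$, write $u_0=\gamma\circ f$ with $df=v_0$ in a local trivialization of $\mathcal I$. For $\varphi\in\mathcal I_x$ with $|\varphi|\le\delta$, put
$$u_0(x)+\varphi:=\gamma(f(x)+\varphi).$$
For a fixed small $\delta$ this is well defined on a neighborhood of $L$. Indeed, it is the value of $u_0$ after flowing from $x$ for time $\varphi$ along $\nabla f/|\nabla f|^2$. If $|\psi|\le\delta$ and $v_0+d\psi$ is $g$-harmonic, then $u_0+\psi$ is a $g$-harmonic map with differential $v_0+d\psi$.

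*The outer problem.* Given $\varphi\in C^0(\partial N^-;\mathcal I)$, solve the linear Dirichlet problem
$$d^{*_g}(v_0+d\psi)=0\ \text{ on }R,\qquad \psi|_{\partial N^-}=\varphi.$$
Write $\psi=P_g\varphi+b_g$, where $P_g$ is harmonic extension. Then $\|P_g\varphi\|_\infty\le\|\varphi\|_\infty$, and $\|b_g\|_\infty\to0$ as $g\to g_0$.

There is $\kappa<1$ such that, for all $g$ near $g_0$,
$$\sup_{\partial N^+}|P_g\varphi|\le\kappa\|\varphi\|_\infty.\tag{2}$$
Otherwise a limit of counterexamples would be a $g_0$-harmonic section on $\operatorname{int}R$ whose norm attains an interior maximum $1$. Its norm would then be constant, so it would trivialize $\mathcal I$. This contradicts condition 2.

*The contraction.* Let $\mathcal B$ be the closed $\delta$-ball in $C^0(\partial N^-;\mathcal I)$. Take $g$ so close to $g_0$ that $\kappa\delta+\|b_g\|_\infty\le\delta$. For $\varphi\in\mathcal B$, let $\psi$ be as above. Let $u$ be the $g$-harmonic map on $N^+$ with boundary values $u_0+\psi$; it is equivariant by uniqueness. For $x\in\partial N^-$, define $S_g\varphi(x)$ by requiring $u_0(x)+S_g\varphi(x)$ to be the point of the segment $u_0(x)+[-\delta,\delta]$ nearest to $u(x)$.

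Nearest point projection is 1-Lipschitz, and the distance between harmonic maps satisfies the maximum principle. So by (2), $S_g:\mathcal B\to\mathcal B$ is a $\kappa$-contraction. Let $\varphi_g$ be its fixed point, with associated $\psi_g$ and $u_g$.

*Convergence.* Let $\bar u_g$ be the $g$-harmonic map on $N^+$ with boundary values $u_0$. Its $g_0$-energy tends to that of $u_0$. By (1), the Poincaré inequality and the interior Lipschitz bound, $\bar u_g\to u_0$ locally uniformly. Also
$$d(u_g,\bar u_g)\le\kappa\|\varphi_g\|_\infty+\|b_g\|_\infty.$$
Hence $\|\varphi_g\|_\infty\le\kappa\|\varphi_g\|_\infty+o(1)$. It follows that $\psi_g\to0$ uniformly and $u_g\to u_0$ locally uniformly.

*Matching.* Near each point of $\partial N^-$, the map $u_0$ uses at most two legs. By Lemma 2.1 and compactness, $u_g$ uses only the same legs there when $g$ is near $g_0$. So near $\partial N^-$ the map $u_g$ is $u_0$ plus a small smooth section, which equals $\varphi_g$ on $\partial N^-$.

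Thus $u_g$ and $u_0+\psi_g$ are harmonic maps on $L$ with the same boundary values, and so they coincide. The forms $du_g$ on $\operatorname{int}N^+$ and $v_0+d\psi_g$ on $R$ therefore patch together to give $v_g$. ∎

## 4. A tetrahedral vertex on every manifold

### Blocks

A *block* is a compact connected oriented Riemannian manifold with a Z/2 harmonic 1-form that has no zeros on the boundary and pulls back to zero there.

Any compact connected oriented manifold with exactly two boundary components can be made a block. Take $df$, where $f$ is harmonic with boundary values $0$ and $1$, and apply the Hopf lemma.

The next lemma uses Calabi's idea of choosing the metric to fit the form, as in [C, CHY, CH].

**Lemma 4.1.** *Glue two blocks by an orientation-reversing diffeomorphism between one boundary component of each. After isotoping the gluing map, scaling one form by a constant, and changing the metrics near the seam, the result is a block.*

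*Proof.* Near the seam $S$ write the two forms as $ds$, with $s\le0$ on the first block and $s\ge0$ on the second. Flowing along $\nabla s/|\nabla s|^2$ gives collars $S\times(-\epsilon,0]$ and $S\times[0,\epsilon)$. On each collar $*ds$ is closed and is annihilated by $\partial_s$, so it is pulled back from a volume form on $S$.

Scale the second form so that the two total volumes agree. By Moser's theorem, after an isotopy both volume forms equal the same form $\omega$. A product metric $ds^2+h$, where $h$ has volume form $\omega$, also satisfies $*ds=\omega$.

For $n\ge3$, the map $g\mapsto\sqrt{\det g}\,g^{-1}$ is a diffeomorphism of the space of positive definite matrices. The condition $*ds=\omega$ is affine in $\sqrt{\det g}\,g^{-1}$. A partition of unity therefore joins the three metrics while preserving this condition. ∎

### Two model functions

Let $e_1,\dots,e_4\in S^2$ be the vertices of a regular tetrahedron, and put
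$$C_a=\{x\in\mathbb R^3:\ x\cdot e_a\ge x\cdot e_b\text{ for all }b\}.$$
On each spherical triangle $C_a\cap S^2$, let $\Phi\ge0$ be the first Dirichlet eigenfunction with maximum $1$. Write its eigenvalue as $\alpha(\alpha+1)$ with $\alpha>0$.

The triangle is strictly contained in a hemisphere. It strictly contains the cap $\{x\cdot e_a\ge1/\sqrt3\}$, whose first eigenfunction is $3(x\cdot e_a)^2-1$, with eigenvalue $6$. Hence
$$1<\alpha<2.\tag{3}$$

On $S^3\subset\mathbb C^2=\mathbb R^3\times\mathbb R$ consider the two-valued functions
$$F_1(z,w)=\operatorname{Re}(z^{3/2}w),\qquad F_2(x,t)=\pm|x|^\alpha\,\Phi(x/|x|).$$
The second is continued across the faces of the $C_a$ by odd reflection. It is the tetrahedral model of Taubes–Wu [TW].

The function $F_1$ branches along the circle $\Lambda_1=\{z=0\}$. The function $F_2$ branches along a graph $\Lambda_2$ consisting of four arcs joining the poles $x=0$. Both are restrictions of homogeneous harmonic functions, so $\Delta F_i=-\nu_iF_i$ on $S^3\setminus\Lambda_i$ for constants $\nu_i$. We need two more properties.

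* The nodal sets $\Pi_i=\{F_i=0\}$ are connected, and $S^3\setminus\Pi_1$ is connected. For $\Pi_2$ this is clear. The set $\Pi_1=\{z^3w^2\in(-\infty,0]\}$ meets each torus $|z|=\text{const}$ in a single nonseparating curve, which gives the other two claims.
* Near $\Lambda_i$ we have $dF_i\ne0$ off $\Lambda_i$, and $|F_i|/|dF_i|\to0$ at $\Lambda_i$. For $F_1$ this follows from the formula. For $F_2$ it follows from homogeneity, the Hopf lemma, and separation of variables at a corner of the triangle. There $\Phi\sim c\,r^{3/2}\sin(3\theta/2)$ with $c>0$, and the expansion may be differentiated.

Choose a smooth neighborhood $U$ of $\Pi_i$ of such small volume that its first Dirichlet eigenvalue exceeds $\nu_i$. The solution of $\Delta\phi=-\nu_i\phi$ with $\phi|_{\partial U}=1$ is then positive. The quotient $f_i=F_i/\phi$ satisfies $\operatorname{div}(\phi^2\nabla f_i)=0$, so it is harmonic for the metric $\phi^4g_{S^3}$. By the second property, $df_i\neq0$ on a punctured neighborhood of $\Lambda_i$.

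Let $\epsilon<\min_{\partial U}|f_i|$ be a small positive regular value of $|f_i|$, and put
$$W_i=\{x\in U:|f_i(x)|\le\epsilon\}.$$
By the minimum principle each component of $W_i$ meets $\Pi_i$. So $W_i$ is connected, and it is a block with the form $df_i$.

The complement of $W_1$ is connected for small $\epsilon$. To see this, fix a compact connected subset of $S^3\setminus\Pi_1$ containing $S^3\setminus U$. For small $\epsilon$ it misses $W_1$, and by the maximum principle it meets every component of $S^3\setminus W_1$. Since closed surfaces separate $S^3$, the boundary $\partial W_1$ is also connected.

Remove a ball from the complement of $W_1$. What remains has two boundary components, so it is a block. Gluing it to $W_1$ gives a block structure on $B^3$ with branch set $\Lambda_1$. We call this block the *cap*.

**Proposition 4.2.** *Every closed connected oriented $n$-manifold $M$, $n\ge3$, has a metric and a form of star type with the following property. In a chart $(x,y)\in\mathbb R^3\times\mathbb R^{n-3}$ centered at a branch point, $u_0$ maps to $S_4$, the preimage of the $a$-th open leg is $\{x\in\operatorname{int}C_a\}$, and $\operatorname{ord}_{u_0}(0)=\alpha$.*

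*Proof.* Let $Q$ be a point if $n=3$, and $S^{n-3}$ if $n\ge4$. The product of a block with $Q$ is a block. Both $W_2\times Q$ and $B^3\times Q$ embed in an $n$-ball.

Embed $W_2\times Q$ in a ball in $M$. It is connected and each of its boundary components separates $M$. So each complementary component has connected boundary. Remove a copy of $B^3\times Q$ from the interior of each such component. What remains is connected with two boundary components, and so is a block. Give each removed piece the block structure $(\text{cap})\times Q$.

The pieces are glued in the pattern of a tree. Repeated use of Lemma 4.1 therefore gives a metric $g_0$ and a form $v_0$ on $M$. Its branch set is the disjoint union of $\Lambda_2\times Q$ and copies of $\Lambda_1\times Q$. Take small nested regular neighborhoods $N^\pm$ of this set. Condition 1 holds because $df_i\ne0$ on a punctured neighborhood of $\Lambda_i$. Condition 2 holds because the branch set has codimension two and its meridians have monodromy $-1$.

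Near $\Lambda_2\times Q$, send a point of the $a$-th nodal domain to the point at distance $|f_2|$ along the $a$-th leg of $S_4$. Near $\Lambda_1\times Q$, pass to the threefold cover on which $w^{1/3}$ is defined. There $F_1=\operatorname{Re}\big((zw^{2/3})^{3/2}\big)$ has three nodal domains, and the same recipe gives an equivariant map to $S_3$. Scale these maps by the constants used in the gluing.

The resulting map $u_0$ is Lipschitz, and it is harmonic off the branch set, which has zero capacity. On any small ball, its distance to its harmonic replacement is bounded, lies in $H^1_0$, and is subharmonic off a set of zero capacity. That distance is therefore zero. So $u_0$ is harmonic and condition 3 holds.

Finally, near a pole of $W_2$ the function $|u_0|$ is a positive smooth multiple of $|x|^\alpha\Phi(x/|x|)$. This gives the required chart. ∎

## 5. Proof of Theorem A

Apply Theorem 3.1 to the form of Proposition 4.2. By (3) and upper semicontinuity, $\operatorname{ord}_{u_g}<2$ on a fixed compact neighborhood $O\subset\operatorname{int}N^+$ of the center of the chart, for all $g$ near $g_0$. After rescaling the coordinates we may take $O=\{|x|\le1\}\times D$, where $D$ is a closed disc in $\mathbb R^{n-3}$.

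At an ordinary zero the order is at least $2$. Hence **every zero of $v_g$ in $O$ is a branch point.**

Let $E_a$ be the intersection of $O$ with the closure of the preimage of the $a$-th open leg under $u_g$. These four sets cover $O$. By uniform convergence and Lemma 2.1, $E_a$ converges in the Hausdorff metric to $O\cap\{x\in C_a\}$ as $g\to g_0$.

Let $P=\{\xi\in[0,\infty)^4:\min_a\xi_a=0\}$. Projection along $(1,1,1,1)$ identifies $P$ homeomorphically with $\mathbb R^3$. Let $A_a\subset P$ be the $a$-th coordinate half-axis. For fixed $y\in D$, define
$$\Psi:\overline B_1\to P,\qquad\Psi(x)=\big(\operatorname{dist}((x,y),E_a)\big)_{a=1}^4,$$
using Euclidean distance in the chart. Put $\Theta=\Psi^{-1}(A_1\cup\dots\cup A_4)$. If $x\in\Theta$, then $(x,y)$ lies in three of the $E_a$, so no neighborhood of it maps into a geodesic. By (H2) it is a zero of $v_g$. Thus
$$\Theta\times\{y\}\subset\Sigma.$$

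For $g=g_0$ we have $\Psi(x)=(\operatorname{dist}(x,C_a))_a$. At each $x$ this has the same vanishing coordinates as the homeomorphism $x\mapsto(\max_bx\cdot e_b-x\cdot e_a)_a$ from $\mathbb R^3$ to $P$. The straight-line homotopy shows that $\Psi$ has degree $\pm1$ at $0$. Therefore, for all $g$ near $g_0$, all $y\in D$ and all $r\in[\frac12,1]$,
$$0\notin\Psi(\partial B_r),\qquad\deg(\Psi,B_r,0)=\pm1.$$
In particular, the four compact sets $T_a=\Psi^{-1}(A_a)\cap\partial B_r$ are disjoint.

**Claim 1.** *Some component of $\Theta\cap\overline B_r$ meets all four sets $T_a$.*

Suppose not. In a compact metric space, each component is the intersection of its clopen neighborhoods. So $\Theta\cap\overline B_r$ is a finite disjoint union of compact sets $\Theta_i$, each missing some $T_{a(i)}$.

Choose open neighborhoods of the $\Theta_i$ with disjoint closures, and let $V_i$ be their intersections with $B_r$. Then $\Psi(\partial V_i)$ misses $A_{a(i)}$. This half-axis joins $0$ to infinity, so $\deg(\Psi,V_i,0)=0$. Summing over $i$ gives total degree zero, a contradiction.

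**Claim 2.** *$\Theta$ is not contained in a space whose components are points and countably many 1-manifolds, with or without boundary.*

Suppose it is. A function on a second countable space has only countably many local maximum values. So we can choose $r\in(\frac12,1)$ that is not a local maximum value of $|x|$ on any of these 1-manifolds.

The continuum from Claim 1 is then an arc or a circle in one of them. It lies in $\overline B_r$, so by the choice of $r$ it meets $\partial B_r$ only at its endpoints. But it meets $\partial B_r$ in at least four points. This is a contradiction.

If $n=3$, Claim 2 and Lemma 2.2 show that $\Sigma$ contains a triod.

For general $n$, suppose that the non-smooth points of $\Sigma$ are $\mathcal H^{n-3}$-null. Then almost every slice $\{y=\text{const}\}$ misses them. By Sard's theorem, almost every slice meets the rest of $\Sigma$ in a manifold of dimension at most one. This contradicts Claim 2. ∎

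The fine structure of tetrahedral junctions in optimal partitions is studied in the recent paper [TJ]. The proof above does not need it.

## 6. A volume obstruction

From now on $n=3$. Let $\Gamma=\pi_1M$ act on a simplicial tree $T$.

A *marking* consists of a $\Gamma$-invariant set $\mathcal V$ of vertices and, for each $q\in\mathcal V$, a map $\xi_q$ from the directions at $q$ to $\mathbb{CP}^1$. We require $\xi_{\gamma q}\circ\gamma$ and $\xi_q$ to differ by an element of $\mathrm{PSL}_2(\mathbb C)$, for all $\gamma$ and $q$. For any edge $e$ of $T$, write $\xi_q(e)$ for the value of $\xi_q$ on the direction from $q$ to $e$.

Let $\operatorname{Vol}$ be the signed volume of an ideal tetrahedron in $\mathbb H^3$. It is a bounded, alternating, $\mathrm{PSL}_2(\mathbb C)$-invariant cocycle on $\mathbb{CP}^1$. For edges $e_0,\dots,e_3$ of $T$, put
$$c(e_0,\dots,e_3)=\sum_{q\in\mathcal V}\operatorname{Vol}\big(\xi_q(e_0),\dots,\xi_q(e_3)\big).$$
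This kind of extension over a tree is familiar in bounded cohomology [B+].

Four edges lie in four distinct directions from at most one vertex, so at most one term is nonzero. Thus $c$ is a bounded, alternating, $\Gamma$-invariant cocycle. The edges of a geodesic occupy at most two directions from any vertex. Hence
$$c(e_0,\dots,e_3)=0\quad\text{whenever three of the }e_i\text{ lie on a geodesic.}\tag{4}$$

Triangulate $M$, and label the vertices of $\widetilde M$ equivariantly by edges of $T$. Let $\operatorname{Vol}(M,T)$ be the sum, over the oriented tetrahedra of $M$, of $c$ evaluated on the labels of a lift.

The chain complex of tuples of edges is acyclic, and $\Gamma$ acts freely on $\widetilde M$. So this number is independent of the triangulation and the labels. It is the value on $[M]$ of the class in $H^3(\Gamma;\mathbb R)$ defined by $c$.

**Theorem 6.1.** *Suppose $\operatorname{Vol}(M,T)\ne0$. Let $u:\widetilde M\to T$ be nonconstant, equivariant, and harmonic for some metric. Then the zero locus $Z\subset M$ of $du$ has a component $K$ such that, for every connected open $O\supset K$, the image of $\pi_1O$ in $\Gamma$ is non-amenable. This component contains a triod.*

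*Proof.* Suppose there is no such component. Using clopen neighborhoods as in §5, write $Z$ as a finite disjoint union of compact sets $Z_i$, each contained in a connected open set $O_i$ with amenable image. Choose $\eta>0$ so that the $\eta$-neighborhoods of the $Z_i$ are disjoint and lie in the $O_i$.

Triangulate $M$, and let $V_i$ be the sum of the oriented tetrahedra contained in the $\eta$-neighborhood of $Z_i$. Call the other tetrahedra *outer*. By (H2) and compactness, if the triangulation is fine enough, every lift of an outer tetrahedron has a neighborhood that $u$ maps into a geodesic.

Label each vertex $x$ of $\widetilde M$, equivariantly, by an edge whose interior contains $u(x')$ for some $x'$ very close to $x$. The labels of an outer tetrahedron then lie on a geodesic. By (4), outer tetrahedra contribute zero.

Fix $i$. Choose a component of the preimage of $O_i$, and let $H$ be its stabilizer, which is amenable. We use Gromov's averaging argument. Fix an edge $e_*$ and a left-invariant mean on $H$, and put
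$$b(e_0,e_1,e_2)=\operatorname*{mean}_{h\in H}\ c(he_*,e_0,e_1,e_2).$$
The cochain $b$ is alternating and $H$-invariant, and its coboundary is $c$. It therefore descends to the subcomplex underlying $V_i$, and $c(V_i)=b(\partial V_i)$.

By (4), $b$ vanishes on triples of edges lying on a geodesic. Every triangle of $\partial V_i$ is a face of an outer tetrahedron, so $b(\partial V_i)=0$. Thus $\operatorname{Vol}(M,T)=0$, a contradiction.

Finally, a point, arc or circle in $M$ is an absolute neighborhood retract. It therefore has a neighborhood that deforms into it within $M$, and such a neighborhood has cyclic image in $\Gamma$. By Lemma 2.2, $K$ contains a triod. ∎

We compute the invariant in the following situation. Cut $M$ along incompressible tori, with dual tree $T_0$. Let $X$ be one piece, and let $p_0\in T_0$ be the vertex of a lift $\widetilde X$, with stabilizer $G=\pi_1X$. Suppose that:

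- $F:T_0\to T$ is an equivariant simplicial map taking edges onto edges, and $p=F(p_0)$;
- $\mathcal V=\Gamma p$ and $F^{-1}(\mathcal V)=\Gamma p_0$;
- $\xi_p$ is equivariant for a representation $\rho:G\to\mathrm{PSL}_2(\mathbb C)$.

**Lemma 6.2.** *Suppose $\rho$ is the holonomy of a complete finite volume hyperbolic structure on $\operatorname{int}X$, or on a closed Dehn filling of $X$. Then $|\operatorname{Vol}(M,T)|$ is the volume of that structure.*

*Proof.* Triangulate $M$ with the tori as subcomplexes. Label the vertices on a lifted torus by the image of its dual edge. Label the vertices inside a lifted piece, equivariantly, by images of edges at the corresponding vertex of $T_0$.

The labels of each tetrahedron then share a vertex $q$, and only the term of $c$ at $q$ can be nonzero. So only the tetrahedra of $X$ contribute. Their contribution is the sum of signed volumes given by a $\rho$-equivariant map from the vertices of $\widetilde X$ to $\mathbb{CP}^1$ that is constant on each boundary component.

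Extend this map by those constants over the cones on the boundary tori, or over the filling solid tori. All added tetrahedra are degenerate. The sum is now the standard formula for hyperbolic volume in terms of a straightened ideal fundamental cycle [Th, NY]. ∎

## 7. Ordinary zeros are generically isolated

The next theorem is an analogue of [C, Theorem 1.4] for forms that come from trees. It makes no assumption on the branch set, so Donaldson's deformation theory is unavailable. We use (1) instead.

**Theorem 7.1.** *Let $\pi_1M$ act on a simplicial tree, fixing no point and no end. The differential $v_g$ of an equivariant minimizer depends only on $g$. For a residual set of metrics, all ordinary zeros of $v_g$ are nondegenerate, and hence isolated in $Z$.*

*Proof.* Identify a metric with the density-valued bilinear form $\sigma(\xi,\eta)=g(\xi,\eta)\,d\mathrm{vol}_g$, as in Lemma 4.1.

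Let $u,u'$ be minimizers for $\sigma,\sigma'$, with differentials $v,v'$. Near almost every point, each map takes values in a single edge. So the differential of $d(u,u')$ is almost everywhere of the form $\pm v\pm v'$. By (1),
$$\int_M\min_\pm\sigma(v\pm v',v\pm v')\le\int_M\big(\sigma(v',v')-\sigma(v,v)\big).\tag{5}$$
The right side vanishes if $\sigma'=\sigma$, and tends to zero as $\sigma'\to\sigma$. Thus the two-valued form $v_\sigma$ is unique, and it is continuous in $\sigma$ in the $L^2$ sense.

**Step 1: reduction.** Fix a countable family of pairs $K\subset B$ of concentric coordinate balls, with $K$ closed and $B$ open, such that every point lies in some $K$ with $B$ arbitrarily small. For each pair define two sets of metrics:

- $\mathcal A$ consists of those $\sigma$ for which $v_\sigma=\pm df$ on $B$, where $f$ is a harmonic function with a degenerate critical point in $K$.
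- $\mathcal O$ consists of those $\sigma$ that admit harmonic coordinates on a neighborhood of $K$.

The set $\mathcal A$ is closed, by (5) and interior estimates. The set $\mathcal O$ is open, by continuous dependence in the Dirichlet problem. Every metric with a degenerate ordinary zero lies in $\mathcal A\cap\mathcal O$ for some pair. It therefore suffices to show that $\mathcal A\cap\mathcal O$ has empty interior.

Suppose $\sigma_0$ is an interior point, with $v_{\sigma_0}=\pm df_0$ on $B$.

**Step 2: a three-parameter family.** Choose concentric balls
$$K\subset B_0\Subset B_1\Subset B_2\Subset B$$
with $\sigma_0$-harmonic coordinates $y_1,y_2,y_3$ on $B_1$. Choose $\psi_i\in C_c^\infty(B_1)$ equal to $y_i$ on $B_0$. By cutting off a primitive of $*dy_i$, choose a coclosed 1-form $\theta_i$, compactly supported in $B_1$ and equal to $dy_i$ on $B_0$.

Fix $\varepsilon>0$. The form $d\psi_i-\theta_i$ vanishes on $B_0$, and $\{df_0=0\}$ is a null set. So there is a smooth 1-form $\omega_i$, compactly supported in $B_1\setminus(\overline B_0\cup\{df_0=0\})$, with
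$$\|\omega_i-d\psi_i+\theta_i\|_{L^2}\le\varepsilon.$$
Choose a smooth symmetric form $s_i$, supported in $\operatorname{supp}\omega_i$, with $s_i(df_0,\cdot)=-\sigma_0(\omega_i,\cdot)$. Put $\sigma_t=\sigma_0+\sum t_is_i$.

For small $t\in\mathbb R^3$ we have $\sigma_t\in\mathcal A$, so $v_{\sigma_t}=\pm df_t$ on $B$. By (5), interior estimates and unique continuation, we may choose the signs so that $df_t\to df_0$ in $C^\infty_{\rm loc}(B)$ as $t\to0$.

For small $t,t'$, put
$$\tau=t'-t,\quad\beta=df_{t'}-df_t,\quad\bar v=\tfrac12(df_t+df_{t'}),\quad\bar\sigma=\tfrac12(\sigma_t+\sigma_{t'}),\quad s=\sigma_{t'}-\sigma_t.$$
Adding (5) to the same inequality with the two metrics exchanged gives
$$\int_Bm\le-\int_Bs(\bar v,\beta),\tag{6}$$
where $m$ is the average of the two integrands on the left.

On $B_2$, the density $m$ is comparable to $\min(|\beta|,|\bar v|)^2$. It equals $\bar\sigma(\beta,\beta)$ wherever $|\bar v|\ge C|\beta|$. For small $t,t'$ this includes the supports of the $s_i$.

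**Step 3: a Lipschitz bound.** We show that
$$\sup_{B_1}|\beta|\le C|\tau|.\tag{7}$$
Constants in this step may depend on $\varepsilon$. By (6) and Cauchy–Schwarz, $\int_Bm\le C|\tau|^2$. Since $\beta$ and $\bar v$ are bounded on $B_2$,
$$\int_{B_2}|\beta|^2|\bar v|^2\le C|\tau|^2.\tag{8}$$

By unique continuation, for some $k$ the $k$-jet of $df_0$ vanishes nowhere on $\overline B_2$. For small $t,t'$, Taylor's theorem then gives
$$\int_{B_r(x)}|\bar v|^2\ge c\,r^{3+2k}\quad\text{whenever }B_r(x)\subset B_2.\tag{9}$$
The $\sigma_t$-Laplacian of $f_{t'}-f_t$ is $O(|\tau|)$ in $C^1(\overline B_2)$. So on such balls
$$\sup_{B_{r/2}(x)}|\nabla\beta|\le C\Big(r^{-1}\sup_{B_r(x)}|\beta|+|\tau|\Big).\tag{10}$$

Let $\delta(x)=\operatorname{dist}(x,\partial B_2)$, and let $x$ maximize $\delta^{k+3/2}|\beta|$. If $|\beta(x)|\le|\tau|$, then (7) follows. Otherwise, maximality gives $|\beta|\le C|\beta(x)|$ on $B_{\delta(x)/2}(x)$. By (10), $|\beta|\ge|\beta(x)|/2$ on $B_{c\delta(x)}(x)$. Now (8) and (9) give $\delta(x)^{3+2k}|\beta(x)|^2\le C|\tau|^2$, and (7) follows again.

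**Step 4: the first variation.** Use the $\bar\sigma$ inner product on $L^2(B_1)$, and let $o(\cdot)$ refer to $t,t'\to0$. Define $\omega$ by $\bar\sigma(\omega,\cdot)=-s(\bar v,\cdot)$. Then $\omega=\sum\tau_i\omega_i+o(|\tau|)$.

The subset of $B_1$ on which $m\ne\bar\sigma(\beta,\beta)$ has measure tending to zero. So (6) and (7) give
$$\langle\beta-\omega,\beta\rangle\le o(|\tau|^2).$$

Put $\psi=\sum\tau_i\psi_i$, $\theta=\sum\tau_i\theta_i$ and $\zeta=\beta-d\psi$. Subtracting the equations for $f_t$ and $f_{t'}$, tested against $\psi$, gives $\langle\beta-\omega,d\psi\rangle=0$. The form $\zeta$ is exact and is $O(|\tau|)$, and $\theta$ is $\sigma_0$-coclosed with compact support. So $\langle\theta,\zeta\rangle=o(|\tau|^2)$. Therefore
$$\|\zeta\|^2=\langle\beta-\omega,\beta\rangle+\langle\omega-d\psi,\zeta\rangle\le\|\omega-d\psi+\theta\|\,\|\zeta\|+o(|\tau|^2).$$
It follows that $\|\zeta\|\le(\sqrt3\,\varepsilon+o(1))|\tau|$.

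On $B_0$ all the metrics $\sigma_t$ agree, so $\zeta$ is harmonic there. Hence $|\zeta|\le C_0\|\zeta\|$ on a fixed open ball $K'\supset K$, with $C_0$ independent of $\varepsilon$.

Let $J(t,x)\in\mathbb R^3$ be the components of $df_t(x)$ in the basis $dy_i$. Choosing first $\varepsilon$ and then $r$ small, we obtain
$$|J(t',x)-J(t,x)-(t'-t)|\le\tfrac12|t'-t|\qquad(x\in K',\ |t|,|t'|<r).\tag{11}$$

**Step 5: conclusion.** By (11), for each $x\in K'$ there is at most one $t=t(x)$ with $|t|<r$ and $J(t,x)=0$. By the contraction principle, the set of $x$ for which it exists is open. Also
$$|t(x')-t(x)|\le2\,|J(t(x),x')|,$$
so the map $x\mapsto t(x)$ is Lipschitz.

Suppose $x$ is a degenerate critical point of $f_{t(x)}$. For $x'-x$ in the kernel of the Hessian, the right side above is $O(|x'-x|^2)$. So at $x$ the map $t(\cdot)$ either is not differentiable or has singular differential.

By Rademacher's theorem and the area formula, the image of all such points is a null set in $\mathbb R^3$. Thus $\sigma_t\notin\mathcal A$ for almost every small $t$, a contradiction. ∎

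A triod has no isolated points. So for the metrics given by Theorem 7.1, **every triod in $Z$ lies in $\Sigma$.**

## 8. Proofs of Theorems B and C

### Proof of Theorem C

Let $M\to M_0$ have degree $d\neq0$, and let $X$ be a cusped hyperbolic JSJ piece of $M_0$. Let $T$ be the JSJ tree, and let $p$ be the vertex of a lift of $X$. The directions at $p$ correspond to the parabolic fixed points of $\pi_1X$ in $\mathbb{CP}^1$, and this defines a marking. By Lemma 6.2 and naturality,
$$\operatorname{Vol}(M,T)=\pm d\operatorname{Vol}(X)\ne0.$$

The image of $\pi_1M$ has finite index in $\pi_1M_0$, so it moves $p$. It also contains a finite index subgroup of $\pi_1X$, which fixes $p$ but no direction at $p$. Hence it fixes no point and no end of $T$. Apply (H1), Theorem 6.1 and Theorem 7.1. ∎

### The character variety of $Y$

Let $X$ be the figure-eight exterior, with group $G$, meridian $\mu$ and longitude $\lambda$. Let $X'$ be the trefoil exterior, with group $G'$, meridian $\mu'$, longitude $\lambda'$, and central fiber class $h=\mu'^6\lambda'$.

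Integer surgery on a connected sum is a union of the two knot exteriors. Since the figure-eight knot is amphichiral, we may write
$$Y=X\cup X',\qquad\mu'=\mu,\qquad h=\mu^5\lambda.$$
Only this description is used below. Put $\Gamma=\pi_1Y$.

For a representation $\rho$ into $\mathrm{SL}_2(\mathbb C)$, write $x=\operatorname{tr}\rho(\mu)$. We use these standard facts [R, CCGLS, Th].

- **(F1)** For each $x$, the group $G$ has at most two irreducible characters. They satisfy $\operatorname{tr}\rho(\lambda)=x^4-5x^2+2$. For $x=\pm2$ they are faithful.
- **(F2)** A reducible nonabelian representation of $G$ has $x^2=5$. A reducible character of either knot group is determined by $x$, and has trace $2$ on the longitude.
- **(F3)** $G$ has an automorphism $\iota$ with $\iota(\mu)=\mu$ and $\iota(\lambda)=\lambda^{-1}$.
- **(F4)** The Dehn filling $N$ of $X$ along $\mu^5\lambda$ is hyperbolic.
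- **(F5)** $G'$ has exactly one irreducible character for each $x$ with $x^2\ne3$, and no others. Every irreducible representation sends $h$ to $-I$.

Let $\rho_0:G\to\pi_1N\to\mathrm{SL}_2(\mathbb C)$ be a lift of the holonomy of $N$. A lift exists because $H_1(N)=\mathbb Z/5$.

**Lemma 8.1.** *Every irreducible representation $\rho$ of $G$ with $\rho(\mu^5\lambda)=I$ is conjugate to $\vartheta\circ\rho_0$ for some field automorphism $\vartheta$ of $\mathbb C$. There are four such characters, distinguished by $x$. The eigenvalues of $\rho(\mu)$ are not roots of unity.*

*Proof.* The equation $\operatorname{tr}\rho(\mu^5)=\operatorname{tr}\rho(\lambda)$ reads $x^5-5x^3+5x=x^4-5x^2+2$, that is,
$$(x+2)(x^4-3x^3+x^2+3x-1)=0.$$
Faithfulness in (F1) excludes $x=-2$. The quartic is irreducible modulo $2$, so its four roots are Galois conjugate. One of them is the trace of the loxodromic element $\rho_0(\mu)$. This proves the last claim.

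Each root is the meridian trace of some $\vartheta\rho_0$. The representation $\vartheta\rho_0\iota$ has the same meridian trace, but sends $\mu^5\lambda$ to $\vartheta\rho_0(\mu)^{10}\ne I$. By (F1), there is no third irreducible character with this trace. ∎

Twisting by the character $G\to\{\pm1\}$ with $\mu\mapsto-1$ gives the same description of the irreducible representations with $\rho(\mu^5\lambda)=-I$.

Take such a representation $\rho$, with $\rho(\mu)$ diagonal. Its eigenvalues are not roots of unity, so $x^2\neq3$. By (F5) there is an irreducible representation $\rho'$ of $G'$ that agrees with $\rho$ on $\mu$ and $h$. Define the *bending family* $\rho_t:\Gamma\to\mathrm{SL}_2(\mathbb C)$, for $t\in\mathbb C^*$, by
$$\rho_t|_G=\rho,\qquad\rho_t|_{G'}=a_t\rho'a_t^{-1},\qquad a_t=\operatorname{diag}(t,1).$$

**Lemma 8.2.** *The character variety of $\Gamma$ is the union of a finite set and the characters of finitely many bending families.*

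*Proof.* Let $\rho$ be a representation of $\Gamma$.

*Suppose $\rho(G')$ is abelian.* Then $\rho(\lambda)=\rho(\mu)$, and $\rho$ factors through $G/\langle\langle\lambda\mu^{-1}\rangle\rangle$. By (F1) and (F2), either $x=x^4-5x^2+2$ or $x=2$. This leaves finitely many characters.

*Suppose $\rho(G)$ is abelian.* Then $\rho(h)=\rho(\mu)^5$, and $\rho$ factors through $G'/\langle\langle\mu\lambda'\rangle\rangle$. By (F5) and (F2), either $\rho(\mu)^5=-I$ or $x=2$. Again there are finitely many characters.

*Suppose both images are nonabelian.* Then $\rho(h)=\pm I$, because $h$ is central in $G'$. If $\rho|_G$ were reducible, the eigenvalues of $\rho(\mu)$ would be tenth roots of unity, contradicting $x^2=5$. So Lemma 8.1 applies to $\rho|_G$, up to the sign twist. If $\rho|_{G'}$ were reducible, those eigenvalues would be twelfth roots of unity, contradicting Lemma 8.1.

Thus both restrictions are irreducible, and $\rho(h)=-I$. After conjugation, $\rho(\mu)$ is one of finitely many noncentral diagonal matrices. It determines each restriction up to diagonal conjugation. So $\rho$ is conjugate to a member of one of finitely many bending families. ∎

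### Proof of Theorem B

By Lemma 8.2, a divergent sequence of characters has a subsequence in one bending family, with $t\to0$ or $t\to\infty$. Exchanging the coordinates of $\mathbb C^2$ turns the second case into the first.

Regard $\rho_t$ as a representation into $\mathrm{SL}_2(\mathbb C((t)))$, acting on the Bruhat–Tits tree [Se]. The translation length $\ell(\gamma)$ is twice the order of the pole of $\operatorname{tr}\rho_t(\gamma)$ at $t=0$, and is zero if there is no pole.

The group $G$ fixes the standard vertex $p$, and $G'$ fixes the adjacent vertex $p'=a_tp$. They act on the directions at these vertices, each a copy of $\mathbb{CP}^1$, through the irreducible representations $\rho$ and $\rho'$. Neither fixes a direction. So $\Gamma$ fixes no point and no end, and in particular $\ell\not\equiv0$.

The union $T=\Gamma\cdot[p,p']$ is a subtree with one orbit of edges, so it is the minimal invariant subtree. Moreover
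$$\frac{\log(|\operatorname{tr}\rho_t(\gamma)|+2)}{|\log|t||}\longrightarrow\frac{\ell(\gamma)}2\qquad(t\to0).$$
Hence the Morgan–Shalen boundary of the character variety is finite and nonempty. Its points are the projective length functions of these trees $T$.

By [HWZ, Theorems 1.1 and 1.2], the Morgan–Shalen boundary maps onto the Taubes boundary. The map sends a length function to the normalized differential of the equivariant harmonic map to its minimal tree. So for every metric the Taubes boundary is finite and nonempty, and each of its points is a multiple of $du$ for an equivariant minimizer $u:\widetilde Y\to T$, with $T$ as above.

It remains to mark $T$. By Lemma 8.1, there is a field automorphism $\vartheta$ of $\mathbb C$ such that the projectivization of $\vartheta\rho$ is conjugate to that of $\rho_0$. Let $\xi_p$ be the inclusion of the directions at $p$ into $\mathbb{CP}^1$, followed by $\vartheta$. The full stabilizer of $p$ acts on these directions through $\mathrm{SL}_2(\mathbb C)$, by reduction modulo $t$. So $\xi_p$ extends to a marking with $\mathcal V=\Gamma p$.

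The tree dual to the splitting torus maps equivariantly onto $T$, taking edges onto edges. We have $p'\notin\Gamma p$, because $\mathrm{SL}_2$ moves each vertex an even distance. So Lemma 6.2 applies and gives
$$|\operatorname{Vol}(Y,T)|=\operatorname{Vol}(N)>0.$$

By Theorem 6.1, the zero locus of $du$ contains a triod for every metric. Apply Theorem 7.1 to each of the finitely many trees, and intersect the resulting residual sets. For metrics in the intersection, each such triod lies in the branch set. ∎

## References

[B+] M. Bucher, M. Burger, R. Frigerio, A. Iozzi, C. Pagliantini, M. B. Pozzetti, *Isometric embeddings in bounded cohomology*, J. Topol. Anal. 6 (2014).

[C] J. Chen, *Perturbation and pruning of nondegenerate Z/2 harmonic 1-forms*, arXiv:2508.16187.

[CCGLS] D. Cooper, M. Culler, H. Gillet, D. Long, P. Shalen, *Plane curves associated to character varieties of 3-manifolds*, Invent. Math. 118 (1994).

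[CH] J. Chen, S. He, *Examples of Z/2-harmonic 1-forms*, arXiv:2609.18915.

[CHY] J. Chen, S. He, D. Yan, *Calabi surgery for Z/2 harmonic 1-forms*, arXiv:2607.24281.

[D] S. Donaldson, *Deformations of multivalued harmonic functions*, Q. J. Math. 72 (2021).

[GS] M. Gromov, R. Schoen, *Harmonic maps into singular spaces and p-adic superrigidity for lattices in groups of rank one*, Publ. Math. IHÉS 76 (1992).

[HMT] A. Haydys, R. Mazzeo, R. Takahashi, *The index problem for Z₂-harmonic spinors in a three-manifold branching along graphs*, arXiv:2310.15295.

[HS] H. Sun, *Virtual domination of 3-manifolds*, Geom. Topol. 19 (2015).

[HWZ] S. He, R. Wentworth, B. Zhang, *Z/2 harmonic 1-forms, R-trees, and the Morgan–Shalen compactification*, arXiv:2409.04956.

[KS1] N. Korevaar, R. Schoen, *Sobolev spaces and harmonic maps for metric space targets*, Comm. Anal. Geom. 1 (1993).

[KS2] N. Korevaar, R. Schoen, *Global existence theorems for harmonic maps to non-locally compact spaces*, Comm. Anal. Geom. 5 (1997).

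[LPZ] Y. Li, D. Parise, Y. Zhang, *On the regularity of branching loci for Z₂-harmonic spinors*, arXiv:2611.21174.

[N] S. Nadler, *Continuum Theory: An Introduction*, Marcel Dekker, 1992.

[NY] W. Neumann, J. Yang, *Bloch invariants of hyperbolic 3-manifolds*, Duke Math. J. 96 (1999).

[OV] R. Ognibene, B. Velichkov, *Structure of the free interfaces near triple junction singularities in harmonic maps and optimal partition problems*, arXiv:2412.00781.

[P] G. Parker, *Deformations of Z₂-harmonic spinors on 3-manifolds*, arXiv:2301.06245.

[R] R. Riley, *Nonabelian representations of 2-bridge knot groups*, Q. J. Math. 35 (1984).

[Se] J.-P. Serre, *Trees*, Springer, 1980.

[T1] C. Taubes, *PSL(2;C) connections on 3-manifolds with L² bounds on curvature*, Camb. J. Math. 1 (2013).

[T2] C. Taubes, *The zero loci of Z/2 harmonic spinors in dimension 2, 3 and 4*, arXiv:1407.6206.

[Th] W. Thurston, *The Geometry and Topology of Three-Manifolds*, Princeton lecture notes, Chapters 4 and 6.

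[TJ] *Regularity of T-junctions in the optimal partition problem*, arXiv:2612.13914.

[TW] C. Taubes, Y. Wu, *Examples of singularity models for Z/2 harmonic 1-forms and spinors in dimension 3*, arXiv:2001.00227.

[XS] X. Sun, *Regularity of harmonic maps to trees*, Amer. J. Math. 125 (2003).

[Z] B. Zhang, *Rectifiability and Minkowski bounds for the zero loci of Z/2 harmonic spinors in dimension 4*, Comm. Anal. Geom. 30 (2022).
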